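\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{propo}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\DeclareMathOperator{\Res}{Res}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\rs}{\mathbb R}
\newcommand{\zs}{\mathbb Z}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title[The Ashkin--Teller model on planar cubic maps]
{The Ashkin--Teller model on planar cubic maps:
two Ising models on one random lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the generating function of planar cubic maps weighted by the
isotropic Ashkin--Teller model. This solves in particular the model of two
independent Ising configurations carried by the same random map. We find its
critical temperature, and prove that the usual factor $n^{-5/2}$ is replaced
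there by $(n\log n)^{-2}$. The free energy is singular with exponent
$3.213\ldots$, whereas the KPZ relation applied to two decoupled Ising models
gives $2+\sqrt2$.

The proof turns the configurations into bipartite maps with unbounded degrees,
and thus into blossom trees. The equations of these trees are then solved with
theta functions.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The Ising model on random planar maps was solved forty years ago by Kazakov and
Boulatov, by means of an integral over two matrices~\cite{Ka86,BK87}.
Bousquet-M\'elou and Schaeffer later explained this solution
combinatorially~\cite{BMS}. By inserting vertices of degree $2$ on the edges,
they turn Ising configurations into bipartite maps, and they show that these
maps are conjugacy classes of \emph{blossom trees}. The model is now well
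understood; see for instance~\cite{AMS,AMT}.

The next question is what happens when the same map carries \emph{two} Ising
configurations. They are independent once the map is given, but interact
through its geometry. This is the borderline case of two-dimensional quantum
gravity: the central charge is $1$, the largest value for which the KPZ
relation~\cite{KPZ} gives real exponents. In the nineties, models with several
Ising spins were studied by series expansions~\cite{BH}, by
simulations~\cite{BJ,CKR,BFHM}, and in the limit of many spins~\cite{HW}. To our
knowledge, the case of two spins has remained unsolved, and its critical
temperature was known only numerically. The obstacle is that the corresponding
integral involves four matrices whose couplings form a cycle, while the
classical methods require a chain or a tree.

We solve this model on cubic maps. We allow in fact an interaction between the
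two configurations, which gives the isotropic \emph{Ashkin--Teller
model}~\cite{AT,Fan}. Our starting point is that the trees of~\cite{BMS} accept
\emph{arbitrary} weights on the degrees. We keep the product of the two spins
as an Ising spin, and absorb what remains into vertices of unbounded degree,
whose weights are themselves unknown. The equations of the trees then become
invariant under two reflections, and this is what makes them solvable.

\medskip
Let us mention the closest solved models. On one line of its parameter plane,
the Ashkin--Teller model is the four-state Potts model, which was studied on
maps in~\cite{Daul,ZJ,BBM}. The six-vertex model on tetravalent maps, and a
slice of the eight-vertex model, also have central charge $1$. They were solved
in~\cite{KZJ,Kostov}; see~\cite{BMEP,EPZJ} for rigorous treatments of the
six-vertex model, the first of which exhibits the factor $(n\log n)^{-2}$,
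and~\cite{ADS} for a recent bijection. None of these families contains two
independent Ising models.

Several of our tools are borrowed. Fixing the product of the spins and
expanding in the remaining one is classical on regular lattices~\cite{Wegner}.
The contraction of outermost cycles is the gasket decomposition of Borot,
Bouttier and Guitter~\cite{BBG}. Elliptic functions with multipliers were used
for loop and vertex models in~\cite{EK,Kostov}. Finally,
Lemma~\ref{lem:XY}(iii) is a \emph{string equation}, in the sense
of~\cite{Krichever}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A first look at the results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

All our maps are planar and connected, may have loops and multiple edges, and
are rooted at a half-edge. A map is \emph{cubic} if all its vertices have
degree $3$. It then has $2n$ vertices and $3n$ edges, and we call $n$ its
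\emph{size}.

\subsection{Two Ising models on one map}

For $J>0$, let
\[
A_n(J)=\sum_{\mathfrak m}\Big(\sum_{\sigma}\ \prod_{\{i,j\}}
e^{J\sigma_i\sigma_j}\Big)^2 ,
\]
where $\mathfrak m$ runs over cubic maps of size $n$, $\sigma$ over assignments
of spins $\pm1$ to the vertices of $\mathfrak m$, and $\{i,j\}$ over the edges.

\begin{Theorem}[Two Ising models]\label{thm:double}
Define $\phi\in(\pi/2,\pi)$ by $\cos\phi=-e^{-2J}$. The equation
\begin{equation}\label{eq:Jc}
(e^{2J}-1)(e^{2J}-3)=\frac83+\frac{16\pi^2}{3\phi^2}
\end{equation}
has a unique positive solution $J_c\simeq0.9456$. The limit
$\mu(J)=\lim A_n(J)^{1/n}$ exists, and the following holds.
\begin{enumerate}
\item[(i)] If $J\ne J_c$, then $\mu$ is analytic at $J$, and
$A_n(J)\sim C(J)\mu(J)^nn^{-5/2}$ with $C(J)>0$.
\item[(ii)] If $J=J_c$, then
\[
A_n(J)\sim\frac{12\pi(2\pi-\phi)}{(n\log n)^2}\,\mu(J)^n,
\qquad
\mu(J)=\frac{12}{\pi^2}\left(\frac{\phi\sinh^2 2J}{\sin\phi}\right)^3 .
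\]
\item[(iii)] There exist $C>0$ and a function $f$, analytic at $J_c$, such that
as $J\to J_c$,
\[
\log\mu(J)=f(J)-(C+o(1))\,|J-J_c|^{\nu}\log\frac1{|J-J_c|},
\]
where $\nu\simeq3.213$ is the value of $(2\pi-\phi)/(\pi-\phi)$ at $J_c$.
\end{enumerate}
\end{Theorem}

\noindent{\bf Remarks}\\
{\bf 1.} By Kramers--Wannier duality, this also solves the model of two Ising
configurations on the vertices of a triangulation.\\
{\bf 2.} For central charge $1$, the KPZ relation sends the weight $1/2$ of the
Ising energy to $1/\sqrt2$. It thus predicts
$\nu=1/(1-1/\sqrt2)=2+\sqrt2\simeq3.414$ for two decoupled copies, which is not
the true value. A heuristic explanation is that the exponents of the
Ashkin--Teller model vary continuously, so that the coupling induced by the map
does not fade at large scales.

\subsection{The Ashkin--Teller model}

In this model, a pair $(\sigma,\sigma')$ of spin assignments has weight
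\[
\prod_{\{i,j\}}\exp\big(J\sigma_i\sigma_j+J\sigma'_i\sigma'_j
+K\sigma_i\sigma_j\sigma'_i\sigma'_j\big).
\]
Call the vertex $i$ white if $\sigma_i=\sigma_i'$, and black otherwise. Call an
edge \emph{frustrated} if its ends have different colours, and set
\begin{equation}\label{eq:ukappa}
u=\frac{e^{-2K}}{\cosh 2J},\qquad \kappa=\tanh 2J .
\end{equation}
Up to a factor $e^K\cosh2J$, a frustrated edge has weight $u$, and any other
edge has weight $1+\kappa\sigma_i\sigma_j$. Let us fix the colours, expand the
product, and sum over $\sigma$. Only the sets of edges that meet every vertex
an even number of times survive. In a cubic map, they are unions of disjoint
cycles.

We thus define a \emph{configuration} to be a map with white and black
vertices, together with a set of vertex-disjoint monochromatic cycles. The
edges of these cycles are \emph{occupied}. The weight of a configuration is $u$
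per frustrated edge and $\kappa$ per occupied edge. Let $Z_n(u,\kappa)$ be the
total weight of cubic configurations of size $n$. The Ashkin--Teller partition
function, summed over cubic maps of size $n$, is then
\begin{equation}\label{eq:AT}
4^n(e^K\cosh2J)^{3n}Z_n(u,\kappa).
\end{equation}

We assume throughout that $0<u<1$ and $\kappa>0$, which is enough to determine
the polynomials $Z_n$. Set
\begin{equation}\label{eq:param}
c=\frac u{1-u^2},\qquad p=\frac1{2\kappa c},\qquad
\gamma=2p-\frac1u,\qquad \lambda=p^2-(1+\gamma)p,
\end{equation}
and
\begin{equation}\label{eq:U}
U(S,q)=\frac{S^3}3-\frac{1+\gamma}2S^2
+2S^2\sum_{k\ge1}q^k\,\frac{(2kS-\gamma)^2-1+4kSq^k}{1-2\gamma q^k+q^{2k}} .
\end{equation}
We write $U_S$ and $U_q$ for the partial derivatives of $U$. Here is our main
result.

\begin{Theorem}[The generating function]\label{thm:main}
There is a unique pair of power series $S=p+O(T)$ and $q=O(T)$ such that
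\begin{equation}\label{eq:system}
U_S(S,q)=\lambda,\qquad 2q\,U_q(S,q)=T/c^3 ,
\end{equation}
and
\begin{equation}\label{eq:main}
\sum_{n\ge1}\frac{(n+1)(n+2)}{6n}\,Z_n(u,\kappa)\,T^n
=\log\frac q{u\kappa^2T}.
\end{equation}
\end{Theorem}

The first assertion is the implicit function theorem. Indeed, at $(p,0)$ the
Jacobian matrix of~\eqref{eq:system} is triangular, with diagonal entries
$1/u-1$ and $1/(u\kappa^2c^3)$. Hence both series converge near $0$, and
$q=u\kappa^2T+O(T^2)$.

We determine the asymptotic behaviour of $Z_n$ when $|\gamma|<1$. In terms of
spins, our assumptions then read $J>0$ and $-\frac12\log\cosh2J<K<J$. We do not
study the singularities when $K\ge J$.

\begin{Theorem}[The critical curve]\label{thm:asympt}
Assume that $\gamma=\cos\phi$ with $0<\phi<\pi$. Let $T_c$ be the radius of
convergence of $\sum Z_nT^n$, and let
\[
\lambda_c=\Big(\frac16+\frac{\pi^2}{3\phi^2}\Big)\sin^2\phi,
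\qquad \nu=\frac{2\pi-\phi}{\pi-\phi}.
\]
\begin{enumerate}
\item[(i)] If $\lambda\ne\lambda_c$, then $T_c$ is analytic at $(u,\kappa)$,
and $Z_n\sim C(u,\kappa)\,T_c^{-n}n^{-5/2}$ with $C(u,\kappa)>0$.
\item[(ii)] If $\lambda=\lambda_c$, then
\[
Z_n\sim\frac{12\pi(2\pi-\phi)}{(n\log n)^2}\,T_c^{-n},
\qquad T_c=\frac{\pi^2}3\Big(\frac{c\sin\phi}{\phi}\Big)^3 .
\]
\item[(iii)] Near each point of the curve $\lambda=\lambda_c$, there exist an
analytic function $T_0$ and a constant $C>0$ such that, as $(u,\kappa)$ tends
to this point from outside the curve,
\[
T_c=T_0(u,\kappa)+(C+o(1))\,|\lambda-\lambda_c|^{\nu}
\log\frac1{|\lambda-\lambda_c|}.
\]
\end{enumerate}
\end{Theorem}

\noindent{\bf Remarks}\\
{\bf 1.} The first coefficient is
$Z_1=2(1+3\kappa^2+u^3)+6(1+u)(1+\kappa)^2$. Its two terms come from the triple
edge, and from the three rootings of the map made of two loops joined by an
edge.\\
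{\bf 2.} When $\kappa\to0$, a single Ising model remains. In the variables
$y=2S-\gamma$ and $Q=\gamma^2q$, the system~\eqref{eq:system} tends to
\[
(y-1)^2+8Qy=(1/u-1)^2,\qquad Q(y^2-1)+2Q^2=T/c^3 ,
\]
which is algebraic, in agreement with~\cite{BK87,BMS}. By contrast,
Theorem~\ref{thm:asympt}(ii) shows that $\sum Z_nT^n$ is transcendental on the
critical curve.

\bigskip
\noindent{\bf Outline of the paper.}
Section~\ref{sec:trees} goes from configurations to blossom trees, and ends
with a functional equation. We solve it in Section~\ref{sec:solve}, which
proves Theorem~\ref{thm:main}. In Section~\ref{sec:sing} we locate the singular
points of the system~\eqref{eq:system}. Theorems~\ref{thm:asympt}
and~\ref{thm:double} are proved in Section~\ref{sec:transition}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Configurations and trees}\label{sec:trees}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

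In this section, root vertices carry no weight, and the map reduced to one
vertex has root degree $0$. The symbol $\Res$ extracts the coefficient of
$dz/z$.

\subsection{Blossom trees and bipartite maps}

Give a weight $a_k$ to white vertices of degree $k$, and $b_k$ to black ones.
Let $\Phi(x)=\sum_{k\ge1}a_kx^{k-1}$ and $\Psi(y)=\sum_{k\ge1}b_ky^{k-1}$. The
equations
\begin{equation}\label{eq:trees}
\sx=z+[z^{\le1}]\Psi(\sy),\qquad \sy=\frac1z+[z^{\ge0}]\Phi(\sx)
\end{equation}
define two power series in the weights, whose coefficients are Laurent
polynomials in $z$. The series $\sx-z$ and $\sy-1/z$ count blossom trees, the
exponent of $z$ being their charge. Theorems~4.1 and~5.1 of~\cite{BMS} state
that \emph{the generating function of bipartite maps rooted at a black vertex
of degree~$1$ is}
\begin{equation}\label{eq:oneleg}
L_1=[z^0]\sy-[z^2]\Psi(\sy).
\end{equation}

We need roots of any degree. The following formula is due to
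Eynard~\cite[Ch.~8]{Eynard}, and was proved bijectively in~\cite{AB}. We derive
it from~\eqref{eq:oneleg} by re-rooting.

\begin{propo}\label{pro:disc}
Let $D_k$ be the generating function of bipartite maps rooted at a white vertex
of degree $k$. Then, as series in $1/z$,
\[
\sy-\Phi(\sx)=\sum_{k\ge0}D_k\,\sx^{-k-1}.
\]
\end{propo}

\begin{proof}
By~\eqref{eq:trees}, we have expansions, in $1/z$ and $z$ respectively,
\begin{equation}\label{eq:RR}
\sy-\Phi(\sx)=\sum_{k\ge0}R_k\,\sx^{-k-1},\qquad
\sx-\Psi(\sy)=\sum_{k\ge0}R'_k\,\sy^{-k-1},
\end{equation}
with $R_k=\Res\sx^k\sy\,d\sx$ and $R'_k=-\Res\sy^k\sx\,d\sy$. The coefficients
of $z$ and $z^2$ give $R'_0=1$ and $R_1'=L_1$. Integration by parts gives
$R_0=R_0'=1$.

Let $\partial$ be a derivative with respect to a weight, and let
$\omega=\partial\sy\,d\sx-\partial\sx\,d\sy$. Then
$\partial R_k=\Res\sx^k\omega$ and $\partial R'_k=\Res\sy^k\omega$.
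By~\eqref{eq:RR},
\[
\omega=(\partial\Phi)(\sx)\,d\sx+O(z^{-2})\,dz\ \text{ at }\infty,\qquad
\omega=-(\partial\Psi)(\sy)\,d\sy+O(1)\,dz\ \text{ at }0 .
\]
Hence $\omega=z^{-2}dz$ for $\partial=\partial_{b_1}$, and
$\omega=d\,[z^{\ge1}]\sx^k$ for $\partial=k\,\partial_{a_k}$. It follows that
\[
\partial_{b_1}R_k=[z^1]\sx^k=k\,\partial_{a_k}L_1=\partial_{b_1}D_k ,
\]
since the last two series count the same doubly rooted maps.

Let $\mathcal L=\sum_jja_{j+1}\partial_{a_j}$. Deleting a marked black vertex
of degree $1$ gives $\partial_{b_1}D_k=kD_{k-1}+\mathcal LD_k$. The series
$R_k$ satisfy the same relation. Indeed, if $(\sx,\sy)$ solves~\eqref{eq:trees}
for the pair $(\Phi(\cdot+\varepsilon),\Psi)$, then $(\sx+\varepsilon,\sy)$
solves it for $(\Phi,\Psi+\varepsilon)$. If $R_{k-1}=D_{k-1}$, we thus have
$\mathcal L(R_k-D_k)=0$.

A polynomial in the $a_j$ that is annihilated by $\mathcal L$ is constant, as
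one sees by considering the largest index that occurs in it. Applied to each
homogeneous component, this shows that $R_k-D_k$ does not depend on the $a_j$.
When they all vanish, $R_k=\frac1{k+1}[z^{-k}](1+\sum_jb_jz^{-j})^{k+1}$. By
the cycle lemma, this counts non-crossing partitions of $k$ points with a
weight $b_j$ per block of size $j$, and so does $D_k$.
\end{proof}

\subsection{The Ising model with arbitrary degrees}

Consider now maps with white and black vertices, not necessarily properly
coloured, with a weight $u$ per frustrated edge and $g_j$ per vertex of degree
$j$. Let $g(x)=\sum_{j\ge1}g_jx^{j-1}$, and let $M_k(g)$ be the generating
function of these maps when the root vertex is white and has degree $k$.

Let $\mathcal R=\rs((1/z))[[t]]$. We call $x(z)\in\rs[z,1/z][[t]]$
\emph{admissible} if it equals $\sqrt u\,z+1/(\sqrt u\,z)$ at $t=0$. We then
write $y(z)=x(1/z)$.

\begin{propo}\label{pro:ising}
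Let the weights $g_j$ belong to $t\,\rs[[t]]$, with valuations tending to
infinity. Assume that $x$ is admissible and that, in $\mathcal R$,
\begin{equation}\label{eq:ising}
\frac{x-uy}{1-u^2}-g(x)=\sum_{k\ge0}\mu_k\,x^{-k-1},
\end{equation}
with $\mu_k\in\rs[[t]]$ and $\mu_0=1$. Then $\mu_k=M_k(g)$ for all $k$.
\end{propo}

\begin{proof}
Let $h$ be a Laurent polynomial with $h(1/z)=-h(z)$, and let $n\ge1$. The
substitution $z\mapsto z\exp(t^nh(z))$ preserves the assumptions. It adds
$h(z)(\sqrt u\,z-1/(\sqrt u\,z))$ to the coefficient of $t^n$ in $x$, and we
can choose $h$ so as to remove from this coefficient all powers $z^k$ with
$k\ge2$. Doing so for $n=1,2,\ldots$, we may assume that
$x=\sum_{k\le1}x_kz^k$. Then
\begin{equation}\label{eq:trunc}
\frac{x-uy}{1-u^2}-g(x)=\frac1{x_1z}+O(z^{-2}).
\end{equation}
Linearize the coefficients of $z^k$, for $k\ge-1$, at $g=0$. We find the linear
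forms $\dot x_{-k}$ for $k=0$ and $k\ge2$, up to non-zero factors, together
with $\dot x_1-u\dot x_{-1}$ and
$(\dot x_{-1}-u\dot x_1)/(1-u^2)+\dot x_1/u$. This system is invertible.
Hence~\eqref{eq:trunc} determines $x$, and thus the $\mu_k$, as power series in
the $g_j$ with coefficients in $\mathbb Q[u^{\pm1/2},(1-u^2)^{-1}]$. It is
therefore enough to exhibit one solution with $\mu_k=M_k(g)$ when the $g_j$ and
$\bar u=1/u$ are formal variables.

As in~\cite[Sec.~7.1]{BMS}, insert on each edge a sequence of vertices of
degree $2$ and weight $\bar u$, so as to make the map bipartite. Let
$e=\sqrt{u-\bar u}$. The insertions have total weight $u/e^2$ on a frustrated
edge, and $1/e^2$ on any other edge. Thus $M_k(g)=e^kD_k$, where
$a_j=b_j=e^jg_j+\bar u\,\mathbf 1_{j=2}$.

Let $P=[z^1]\sx$. Since $\Phi=\Psi$ and $R_0=1$, the pair
$(\sy(1/(Pz)),\sx(1/(Pz)))$ also solves~\eqref{eq:trees}, and thus equals
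$(\sx,\sy)$. Set $x(z)=e\,\sx(z/\sqrt P)$, so that $y(z)=e\,\sy(z/\sqrt P)$. At
$g=0$ we have $P=1/(1-\bar u^2)$ and $x=\sqrt u\,z+1/(\sqrt u\,z)$.
Proposition~\ref{pro:disc} now reads as~\eqref{eq:ising}, with
$\mu_k=e^kD_k$.
\end{proof}

\subsection{The contraction of cycles}

Let $m_k$ be the generating function of configurations whose root vertex is
white, has degree $k$ and lies on none of the chosen cycles, all other vertices
having degree $3$ and weight $t$.

\begin{propo}\label{pro:equation}
Assume that $x$ is admissible and that, in $\mathcal R$,
\begin{equation}\label{eq:func}
\frac{x-uy}{1-u^2}-tx^2=M(x)+M\Big(\frac1{\kappa t}-x\Big),
\qquad M(x)=\sum_{k\ge0}\mu_k\,x^{-k-1},
\end{equation}
with $\mu_k\in\rs[[t]]$ and $\mu_0=1$. Then $\mu_k=m_k$ for all $k$.
\end{propo}

\begin{proof}
The \emph{inside} of a cycle is the side that does not contain the root.
Contract each outermost cycle, together with its inside, into a vertex of the
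same colour. We obtain a coloured map with no occupied edge.

Suppose that a cycle has $j\ge1$ half-edges pointing outwards and $l\ge0$
pointing inwards. Once an outer half-edge is chosen as origin, which can be
done canonically in a rooted map, there are $\binom{j+l-1}l$ ways to interleave
them. The cycle has weight $(\kappa t)^{j+l}$. If we contract it together with
its \emph{outside}, we obtain, up to an exchange of colours, an arbitrary
configuration counted by $m_l$. Hence $m_k=M_k(g)$, where
\[
g(x)=tx^2+\sum_{j\ge1,\,l\ge0}\binom{j+l-1}l(\kappa t)^{j+l}m_l\,x^{j-1}
=tx^2+\sum_{l\ge0}m_l\Big(\frac1{\kappa t}-x\Big)^{-l-1}.
\]
This system has only one solution $(m_k)$, since $g$ modulo $t^{n+1}$ depends
only on the $m_l$ modulo $t^n$. By Proposition~\ref{pro:ising}, the sequence
$(\mu_k)$ is a solution.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Solving the equations of the trees}\label{sec:solve}
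%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let us set
\begin{equation}\label{eq:change}
tx=c(p-X),\qquad ty=c(p-Y).
\end{equation}
Then $\frac1{\kappa t}-x=\frac ct(p+X)$, and~\eqref{eq:func} becomes
\begin{equation}\label{eq:func2}
\frac{c^2}t\big(Y+\gamma X-X^2+\lambda\big)
=M\Big(\frac ct(p-X)\Big)+M\Big(\frac ct(p+X)\Big).
\end{equation}
The right-hand side is even in $X$. We thus expect the curve described by
$(X,Y)$ to be invariant under $(X,Y)\mapsto(-X,Y+2\gamma X)$, as well as under
$(X,Y)\mapsto(Y,X)$. We shall write down a curve on which these two reflections
act by $w\mapsto1/w$ and $w\mapsto q/w$, and check that it
satisfies~\eqref{eq:func2}.

\subsection{A curve with two symmetries}

In this subsection, $S$ and $q$ are free real parameters, and $\gamma$ is
fixed. We take $0<q<1$, with $q$ small if $|\gamma|\ge1$. For $k\ge1$, let
\[
X_k=2S\,\frac{1-(\gamma+2kS)q^k}{1-2\gamma q^k+q^{2k}},\qquad
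Y_k=2S\,\frac{2kS-\gamma+q^k}{1-2\gamma q^k+q^{2k}},
\]
and define, for $q<|w|<1$,
\[
X(w)=S+\sum_{k\ge1}\big(X_kw^k+Y_kq^kw^{-k}\big),\qquad Y(w)=X(q/w).
\]
We have $X_k+q^kY_k=2S$ and $Y_k+\gamma X_k-q^k(X_k+\gamma Y_k)=4kS^2$. Hence
\begin{align}
X&=S\,\frac{1+w}{1-w}-\sum_{k\ge1}q^kY_k\,(w^k-w^{-k}),\label{eq:Xodd}\\
Y+\gamma X&=(1+\gamma)S+\frac{4S^2w}{(1-w)^2}
+\sum_{k\ge1}q^k(X_k+\gamma Y_k)(w^k+w^{-k}),\label{eq:Yeven}
\end{align}
and these formulae extend $X$ and $Y$ to the annulus $q<|w|<1/q$.

\begin{Lemma}\label{lem:XY}
\begin{enumerate}
\item[(i)] The function $E=Y+\gamma X-X^2+U_S$ is holomorphic in this annulus,
is invariant under $w\mapsto1/w$, and vanishes at $w=1$.
\item[(ii)] On $q<|w|<1$, we have $-\Res Y\,dX=2qU_q$.
\item[(iii)] Let $\delta$ be the derivative along a vector of the
$(S,q)$-plane, at fixed $w$. If $\delta U_S=0$, then for all $w$,
\[
w\,(\delta X\,\partial_wY-\delta Y\,\partial_wX)=\delta(2qU_q).
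\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) By~\eqref{eq:Xodd} and~\eqref{eq:Yeven}, the function $X^2-Y-\gamma X$ is
symmetric, has no pole at $w=1$, and takes there the value
\[
S^2-(1+\gamma)S+\sum_{k\ge1}q^k\big(8kSY_k-2X_k-2\gamma Y_k\big).
\]
This agrees with $U_S$ term by term.

(ii) We have $-\Res Y\,dX=\sum_{k\ge1}kq^k(Y_k^2-X_k^2)$. This agrees with
$2qU_q$ term by term, in view of the following identity, taken at $Q=q^k$ and
$a=2kS$:
\[
\frac{\partial}{\partial Q}\,\frac{Q((a-\gamma)^2-1+2aQ)}{1-2\gamma Q+Q^2}
=\frac{(a-\gamma+Q)^2-(1-(\gamma+a)Q)^2}{(1-2\gamma Q+Q^2)^2}.
\]

(iii) Let $\Omega=\sum\Omega_kw^k$ be the left-hand side. As $\delta U_S=0$, we
may replace $Y$ by $E$ in its definition. By (i), both $E$ and $\delta E$ have
a double zero at $w=1$. Hence $\Omega$ is holomorphic for $q<|w|<1/q$, and
invariant under $w\mapsto1/w$. Thus $\Omega_{-k}=\Omega_k$.

On the other hand, $\Omega$ is the Jacobian of $(X,Y)$ with respect to the
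parameter of the variation and $\log w$. The map $w\mapsto q/w$ exchanges $X$
and $Y$, and has Jacobian $-1$ in these coordinates. Hence it preserves
$\Omega$, and $\Omega_{-k}=q^k\Omega_k$. So $\Omega$ is constant. Integrating
by parts, $\Omega_0=-\delta\Res Y\,dX$, and we conclude with (ii).
\end{proof}

\subsection{The curve counts configurations}

From now on $S$ and $q$ are the solutions of~\eqref{eq:system}. We write
$T=t^2$ and $\Theta=T/c^3$.

\begin{propo}\label{pro:m1}
We have $\dfrac{\partial}{\partial\Theta}\dfrac{t^3m_1}{c^4}=p-S$.
\end{propo}

\begin{proof}
Let $r=-\kappa\sqrt u\,t+O(t^3)$ be a square root of $q$, and set $w=rz$. Then
\[
X=S+\sum_{k\ge1}r^k(X_kz^k+Y_kz^{-k})=p+2pr\Big(z+\frac1{uz}\Big)+O(t^2).
\]
So the series $x$ given by~\eqref{eq:change} is admissible, and $y(z)=x(1/z)$.

Let us check~\eqref{eq:func2}. We first regard $S$ as a series in $q$, using
$U_S=\lambda$. Let $I=(1-w)^2/(4w)$, so that symmetric Laurent polynomials in
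$w$ are polynomials in $I$. Let $\mathcal C$ be the ring of series
$\sum_nq^nP_n(I)$ with $\deg P_n\le2n$. The substitution $w=rz$ sends
$\mathcal C$ into $\mathcal R$.

By~\eqref{eq:Xodd}, the coefficient of $q^n$ in $\frac{1-w}{1+w}X$ is a
polynomial in $I$ of degree at most $n$, equal to $p$ when $n=0$. Since
$(\frac{1+w}{1-w})^2=1+1/I$, the series $I(X^2-p^2)$ is a unit of $\mathcal C$,
with constant term $p^2$. By Lemma~\ref{lem:XY}(i), the coefficient of $q^n$ in
$E$ is a polynomial in $I$ that vanishes at $0$, and its degree is at most $n$.
Thus $E\in qI\mathcal C$. By induction on $n$, we find real numbers $e_{n,j}$
such that
\[
E=\sum_{n\ge1}\ \sum_{j=1}^{2n-1}\frac{e_{n,j}\,q^n}{(X^2-p^2)^j}.
\]
Now $(X^2-p^2)^{-j}$ is a linear combination of the functions
$(p-X)^{-i}+(p+X)^{-i}$, for $1\le i\le j$. This gives~\eqref{eq:func2}. The
$\mu_k$ belong to $\rs[[t]]$, because $q^nt^{-i-1}$ does when $i\le2n-1$.

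Multiply~\eqref{eq:func} by $x^kdx$ and take the residue. This gives
\[
\mu_k=-c\Res x^ky\,dx=-\frac{c^{k+3}}{t^{k+2}}\Res\,(p-X)^k\,Y\,dX .
\]
By Lemma~\ref{lem:XY}(ii) and~\eqref{eq:system}, we have $\mu_0=1$. Hence
Proposition~\ref{pro:equation} applies, and $t^3m_1/c^4=-\Res\,(p-X)Y\,dX$.
Finally, take $\delta=\partial/\partial\Theta$, integrate by parts, and use
Lemma~\ref{lem:XY}(iii):
\[
\delta\,\frac{t^3m_1}{c^4}=\Res\,(p-X)(\delta X\,dY-\delta Y\,dX)
=\Res\,(p-X)\frac{dw}w=p-S.\qedhere
\]
\end{proof}

\subsection{Erasing the root vertex: proof of Theorem~\ref{thm:main}}

The series $2m_1$ counts configurations rooted at a vertex of degree $1$ and of
either colour. Summing over this colour gives a factor $1+u$. The neighbour of
the root may carry a loop. Otherwise, we erase the root vertex and its
neighbour, and obtain a cubic configuration rooted at the edge that we have
just created. In this operation, the weight $1$, $u$ or $\kappa$ of this edge
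replaces a weight $1+u^2$, $2u$ or $\kappa^2$, respectively.

Making this replacement on one of the $3n$ edges, rather than on the root edge,
multiplies the total weight by $3n$. It amounts to applying to $Z_n$ the
operator $3n(1+u^2)+\mathcal V$, where
\[
\mathcal V=u(1-u^2)\,\partial_u+\kappa(\kappa-1-u^2)\,\partial_\kappa .
\]
Since $\mathcal Vc=(1+u^2)c$, we obtain, with $\widehat Z_n=c^{3n}Z_n$,
\[
m_1=(1+u)\,t\,\Big(1+\kappa
+\sum_{n\ge1}\frac{\Theta^n}{6n}\,\mathcal V\widehat Z_n\Big).
\]
One checks that $\mathcal V\gamma=0$ and $\mathcal V\lambda=-1/(2(1+u)c^2)$. We
take $(\gamma,\lambda)$ as coordinates. For fixed $\gamma$, both $p$ and
$\lambda$ range over half-lines, and tend to $+\infty$ together. Then
\[
\frac{t^3m_1}{c^4}=(1+u)(1+\kappa)c^2\Theta^2
-\sum_{n\ge1}\frac{\Theta^{n+2}}{12n}\,\partial_\lambda\widehat Z_n .
\]
By~\eqref{eq:system}, the differential of $\lambda S+\frac12\Theta\log q-U$ is
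$S\,d\lambda+\frac12\log q\,d\Theta$. Hence
$\partial_\lambda\log q=2\,\partial_\Theta S$. Together with
Proposition~\ref{pro:m1}, this shows that for $n\ge1$ the difference
\begin{equation}\label{eq:diff}
[\Theta^n]\log\frac q\Theta-\frac{(n+1)(n+2)}{6n}\widehat Z_n
\end{equation}
depends only on $\gamma$.

Let $p\to\infty$. Then $u\to0$ and $\kappa\to1$, so that $\widehat Z_n\to0$.
Write $S=p\sigma$ and $q=\chi/p$. The function $U/p^3$ is analytic in
$(\sigma,\chi,1/p)$, and equals $\sigma^3/3+8\sigma^4\chi$ at $1/p=0$, while
$\lambda/p^2\to1$. The implicit function theorem still applies at $1/p=0$, and
gives $[\Theta^n]\log(q/\Theta)=O(p^{-3n})$. Hence~\eqref{eq:diff} vanishes,
and~\eqref{eq:main} follows.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Singular points}\label{sec:sing}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now fix $\gamma=\cos\phi$ with $0<\phi<\pi$, and regard again $S>0$ and
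$q\in(0,1)$ as free parameters. We write
\[
q=e^{-\tau},\qquad s=\frac{2S}{\sin\phi},\qquad \psi=2\pi-\phi .
\]
Our aim is to find where the map $(S,q)\mapsto(U_S,2qU_q)$ ceases to be locally
invertible.

\subsection{The Kronecker function}

The facts on elliptic functions used below are classical~\cite{Weil,WW}. Let
\[
\vartheta(v)=\sin\frac v2\prod_{k\ge1}(1-2q^k\cos v+q^{2k}),\qquad
F(v)=\frac{\vartheta'(0)\,\vartheta(v+\phi)}{\vartheta(v)\,\vartheta(\phi)} .
\]
Then $F(v+2\pi)=F(v)$ and $F(v+i\tau)=e^{-i\phi}F(v)$. Modulo the lattice
$2\pi\zs+i\tau\zs$, the function $F$ has one pole, at $0$, and one zero, at
$-\phi$. Kronecker's expansions, along the two periods, are
\begin{align}
F(v)&=\frac12\cot\frac v2+\frac12\cot\frac\phi2
+2\sum_{k,n\ge1}q^{kn}\sin(kv+n\phi)&&(|\Im v|<\tau),\label{eq:K1}\\
F(v)&=\frac{2\pi}\tau\sum_{m\in\zs}
\frac{e^{-\phi_mv/\tau}}{1-e^{-2\pi\phi_m/\tau}},\qquad\phi_m=\phi+2\pi m
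&&(0<\Re v<2\pi).\label{eq:K2}
\end{align}
Write $F=1/v+f_0+f_1v+f_2v^2+\cdots$. Summing over $n$ in~\eqref{eq:K1}, we find
\begin{equation}\label{eq:Uf}
U=-\frac{\sin^3\phi}2\Big(\frac{f_0}2s^2+f_1s^3+f_2s^4\Big),\qquad
f_2=-\sum_{k\ge1}\frac{k^2q^k\sin\phi}{1-2\gamma q^k+q^{2k}}<0 .
\end{equation}
In the same way, with $w=e^{iv}$ and $G=S(F+sF')$,
\begin{equation}\label{eq:XG}
X=i\big(G(v)-G(-v)\big),\qquad
Y=i\big(e^{-i\phi}G(-v)-e^{i\phi}G(v)\big).
\end{equation}

Let $v_1=\pi$, $v_2=\pi+i\tau/2$ and $v_3=i\tau/2$ be the half-periods, and let
$s_j(q)=-F'(v_j)/F''(v_j)$. Thus $G'(v_j)$ vanishes exactly when $s=s_j$.

\begin{Lemma}\label{lem:order}
We have $0<s_3<s_2<s_1<\infty$. As $q\to0$, we have $s_1\to\infty$ and
$s_2\to\cot(\phi/2)$. Moreover, if $s=s_j$, then $G'''(v_j)\ne0$.
\end{Lemma}

\begin{proof}
Let $\wp$ be the Weierstrass function of the lattice. Let $e_j=\wp(v_j)$ and
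$\ell_j=F'(v_j)/F(v_j)$. The addition formula for the Weierstrass zeta function
gives
\[
\ell_j=f_0+\frac{\wp'(\phi)}{2(\wp(\phi)-e_j)} .
\]
Since $\wp'(\phi)<0$ and $\wp(\phi)>e_1>e_2>e_3$, we have
$\ell_1<\ell_2<\ell_3$. Up to a constant factor,
\[
F(\xi+i\tau/2)=\prod_{k\ge1}
\frac{1-2q^{k-1/2}\cos(\xi+\phi)+q^{2k-1}}{1-2q^{k-1/2}\cos\xi+q^{2k-1}},
\]
which shows that $\ell_2<0<\ell_3$. For $\{j,k,l\}=\{1,2,3\}$, the formula for
a shift by a half-period gives
\begin{equation}\label{eq:logF}
-(\log F)''(v_j)=\wp(v_j+\phi)-e_j
=\frac{(e_j-e_k)(e_j-e_l)}{\wp(\phi)-e_j}=(\ell_j-\ell_k)(\ell_j-\ell_l).
\end{equation}
Consequently,
\[
\frac1{s_j}=\frac{\ell_k\ell_l}{\ell_j}-\ell_k-\ell_l,\qquad
\frac1{s_j}-\frac1{s_k}=\frac{(\ell_j-\ell_k)\,\ell_l}{\ell_j\ell_k}
\cdot\frac1{s_l}.
\]
Thus $1/s_3>0$ and $1/s_2>1/s_1$. If $1/s_1>0$, we also obtain $1/s_3>1/s_2$.
As $F(\pi)>0$ and $\ell_1<0$, it remains to prove that $F''(\pi)>0$.

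By~\eqref{eq:K1}, $F''(\pi)=-\frac12\sum_{n\ge1}H'(n\tau)\sin n\phi$, where
\[
H(\xi)=\frac1{\cosh^2(\xi/2)}
=\prod_{k\ge1}\Big(1+\frac{\xi^2}{(2k-1)^2\pi^2}\Big)^{-2}.
\]
This product is the Laplace transform, at $\xi^2$, of a sum of independent
exponential variables. So $H$ is a mixture of functions $e^{-a\xi^2}$ with
$a>0$, and it suffices to show that $\sum_{n\ge1}ne^{-an^2}\sin n\phi>0$ for
all $a>0$. This holds because, by Jacobi's triple product,
$\sum_{n\in\zs}e^{-an^2}\cos n\phi$ has a negative derivative on $(0,\pi)$.

As $q\to0$, Eq.~\eqref{eq:K1} gives $F'(\pi)\to-1/4$, $F''(\pi)\to0$, and
\[
F'(v_2+\xi)=-2\sqrt q\,e^{-i\phi/2}\cos(\xi+\phi/2)+O(q).
\]
The two limits follow.

Finally, $F'''=6(\wp+f_1)F'-12f_2F$. Indeed, the difference of the two sides is
entire and has the same multipliers as $F$, and so it is zero. Since
$\wp'(v_j)=0$, we obtain $G'''(v_j)=-12f_2G(v_j)$ when $G'(v_j)=0$. Now $G$ and
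$G'$ cannot both vanish at $v_j$, because~\eqref{eq:logF} is non-zero.
\end{proof}

\subsection{A domain bounded by cusps}

Let $\cD$ be the set of pairs $(S,q)$ such that $0<q<1$ and
$s_2(q)<s<s_1(q)$. For $j=1,2$, let $\Gamma_j$ be the curve $s=s_j(q)$, for
$0<q<1$, and let $\lambda_j(q)$ be the value of $U_S$ on it.

\begin{propo}\label{pro:fold}
The map $(S,q)\mapsto(U_S,2qU_q)$ has an invertible differential on $\cD$. At a
point of $\Gamma_1$ or $\Gamma_2$, we have $U_{SS}\ne0$, and the restriction of
$2qU_q$ to the level curve of $U_S$, seen as a function of $q$, has a
non-degenerate critical point. The derivatives of $\lambda_1$ and $\lambda_2$
never vanish.
\end{propo}

\begin{proof}
The function $G'$ has a triple pole, hence three zeros modulo the lattice, and
their sum is $-\phi$. On $(0,2\pi)$ it is real and goes from $+\infty$ to
$-\infty$, which gives one zero. On the line $\Im v=\tau/2$, the function
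$e^{i\phi/2}G$ is real and periodic, which gives two more. So there is no other
zero, and these three are simple.

Call $v$ a \emph{cusp} if $G'(v)=G'(-v)=0$. If a cusp is not a half-period,
then $\pm v$ are the two non-real zeros, and the real zero is $2\pi-\phi>\pi$.
This is impossible when $s\le s_1$, since then $G'(\pi)\le0$. By
Lemma~\ref{lem:order}, there is thus no cusp on $\cD$, and $v_j$ is the only
cusp on $\Gamma_j$.

Let $\delta\ne0$ belong to the kernel of the differential, and let
$\zeta=\delta G/G'$. By Lemma~\ref{lem:XY}(iii) and~\eqref{eq:XG}, the function
$\zeta$ is odd. It vanishes at $0$, and satisfies
\[
\zeta(v+2\pi)=\zeta(v),\qquad\zeta(v+i\tau)=\z(v)-i\,\delta\tau .
\]
Its poles are simple, and are cusps. If it has no pole, then $\zeta'$ is
constant, so that $\zeta=0$, $\delta\tau=0$ and $\delta G=0$. As $S$ is the
residue of $G$ at $0$, this forces $\delta=0$. Hence $\zeta$ has a pole, which
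proves the first assertion.

Take now a point of $\Gamma_j$, and any $\delta\ne0$ with $\delta U_S=0$.
Lemma~\ref{lem:XY}(iii), evaluated at the cusp, shows that $\delta$ is in the
kernel. Thus $\zeta$ has a single pole $v_j$, with residue $\varepsilon\ne0$.
It cannot be elliptic, and so $\delta\tau\ne0$. In particular $U_{SS}\ne0$. The
function $\zeta+\delta v_j$ is odd around $v_j$, and therefore
\[
(\delta G+\delta v_j\,G')(v_j+\xi)
=\varepsilon G''(v_j)+\frac\varepsilon2G'''(v_j)\,\xi+O(\xi^2).
\]
The two coefficients on the right are the total derivatives $\delta[G(v_j)]$
and $\delta[G'(v_j)]$. The first is non-zero because the zeros of $G'$ are
simple, and the second by Lemma~\ref{lem:order}. Hence $\delta$ is not tangent
to $\Gamma_j$, that is, $\lambda_j'\ne0$.

Finally, at $v=v_j$, the pair $(G(v),G(-v))$ and its derivative are
$G(v_j)(1,\eta)$ and $G'(v_j)(1,-\eta)$, with $\eta=1$ or $e^{i\phi}$. All
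along the level curve of $U_S$, Lemma~\ref{lem:XY}(iii) thus gives
\[
\frac d{d\tau}(2qU_q)=C\,G'(v_j)\,\frac d{d\tau}[G(v_j)]
\]
for some constant $C\neq 0$. This has a simple zero on $\Gamma_j$.
\end{proof}

\subsection{The tip of the domain}

Let $\rho=s/\tau$, $\alpha=e^{-2\pi\phi/\tau}$ and $\beta=e^{-2\pi\psi/\tau}$.
All estimates below hold as $\tau\to0$, locally uniformly in $\phi$. We
rewrite~\eqref{eq:K2} as
\[
F(v)=\frac\pi\tau\,\frac{e^{(\pi-\phi)v/\tau}}{\sinh(\pi v/\tau)}
+\frac{2\pi}\tau\sum_{m\in\zs}
\frac{\operatorname{sgn}(\phi_m)\,e^{-\phi_mv/\tau}}{e^{2\pi|\phi_m|/\tau}-1}.
\]
Then~\eqref{eq:Uf} gives $U=\frac12\tau V\sin^3\phi$, where
\begin{align}
V&=V_0(\rho)-\pi\rho^2\sum_{m\in\zs}
\frac{\operatorname{sgn}(\phi_m)(1-\phi_m\rho)^2}{e^{2\pi|\phi_m|/\tau}-1}
\notag\\
&=V_0(\rho)-\pi\rho^2\Big((1-\phi\rho)^2\frac\alpha{1-\alpha}
-(1+\psi\rho)^2\frac\beta{1-\beta}+O(\alpha\beta)\Big),\label{eq:V}\\
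V_0(\rho)&=-\frac{\pi-\phi}2\rho^2+\frac{\pi^2-3(\pi-\phi)^2}6\rho^3
+\frac{(\pi-\phi)\phi\psi}6\rho^4 .\notag
\end{align}
Each $e^{-2\pi|\phi_m|/\tau}$ is a monomial in $\alpha$ and $\beta$, so that
$V$ is an analytic function of $(\rho,\alpha,\beta)$. The
system~\eqref{eq:system} becomes
\begin{equation}\label{eq:sysV}
\frac\lambda{\sin^2\phi}=V_\rho,\qquad
\frac\Theta{\sin^3\phi}=\rho V_\rho-V
-\frac{2\pi}\tau\big(\phi\,\alpha V_\alpha+\psi\,\beta V_\beta\big).
\end{equation}
At $\rho=1/\phi$, one computes
\begin{equation}\label{eq:V0}
V_0'=\frac{\lambda_c}{\sin^2\phi},\qquad V_0''=\frac{\pi\psi}\phi,\qquad
\rho V_0'-V_0=\frac{\pi^2}{3\phi^3}.
\end{equation}

\begin{Lemma}\label{lem:tip}
For $j=1,2$, with the sign $+$ for $j=1$ and $-$ for $j=2$,
\begin{equation}\label{eq:lambdaj}
\frac{s_j}\tau\to\frac1\phi,\qquad
\frac{\lambda_j-\lambda_c}{\sin^2\phi}
\sim\pm\frac{2\pi^2\psi^2}{\phi^4}\sqrt{\beta/\alpha}.
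\end{equation}
Moreover, $\lambda_2(q)<\lambda_c<\lambda_1(q)$ for all $q\in(0,1)$.
\end{Lemma}

\begin{proof}
By~\eqref{eq:K2}, in which the terms $m=0$ and $m=-1$ dominate,
\[
\frac{s_j}\tau
=\frac{\sum_m(\pm1)^m\phi_m/\sinh(\pi\phi_m/\tau)}
{\sum_m(\pm1)^m\phi_m^2/\sinh(\pi\phi_m/\tau)}
=\frac1\phi\pm\frac{2\pi\psi}{\phi^3}\sqrt{\beta/\alpha}\,(1+o(1)).
\]
Since $\beta=o(\sqrt{\beta/\alpha})$, Eqs.~\eqref{eq:V}--\eqref{eq:V0}
give~\eqref{eq:lambdaj}. The last assertion follows, as the $\lambda_j$ are
strictly monotone by Proposition~\ref{pro:fold}.
\end{proof}

Let $d=(\lambda-\lambda_c)/\sin^2\phi$. For $d$, $\alpha$ and $\beta$ small,
the first equation of~\eqref{eq:sysV} has a unique solution $\rho$ close to
$1/\phi$. Let $L(d,\alpha,\beta)$ be the corresponding value of
$\rho V_\rho-V$. It is analytic in its arguments and in $\phi$, with
$L_\alpha=-V_\alpha$ and $L_\beta=-V_\beta$. Hence
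\begin{equation}\label{eq:ThetaL}
\frac\Theta{\sin^3\phi}
=L+\frac{2\pi}\tau\big(\phi\,\alpha L_\alpha+\psi\,\beta L_\beta\big).
\end{equation}
When $d=\beta=0$, we have $\rho=1/\phi$ for every $\alpha$. It then follows
from~\eqref{eq:V} and~\eqref{eq:V0} that
\begin{equation}\label{eq:L}
L=B_0(d)+\alpha d^2B_1(d,\alpha)-\beta B_2(d,\alpha,\beta),
\end{equation}
where $B_0$, $B_1$ and $B_2$ are analytic, with respective values
$\pi^2/(3\phi^3)$, $\phi^2/(\pi\psi^2)$ and $4\pi^3/\phi^4$ at the origin.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The phase transition}\label{sec:transition}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{A single dominant singularity}

\begin{Lemma}\label{lem:aperiodic}
The series $\sum Z_nT^n$ has no singularity other than $T_c$ on the circle
$|T|=T_c$. The same holds for the series~\eqref{eq:main}.
\end{Lemma}

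\begin{proof}
Attaching loops to the leaves of binary trees shows that $T_c\le1/4$. Call
\emph{bead} a face of degree $2$ bounded by two unoccupied edges that join two
distinct non-root vertices of the same colour. Distinct beads are disjoint. By
removing all the beads at once and joining up the remaining edges, we obtain a
cubic configuration, called the \emph{core}.

Conversely, the configurations with a given core are obtained by inserting a
sequence of beads on each unoccupied edge. The only constraint is that each
bead of the core receives a new bead on at least one of its two edges. A
non-frustrated (resp.\ frustrated) edge thus gets the weight $h_+$ (resp.\
$h_-$), where
\[
h_\pm(T)=\frac12\sum_{j\ge0}\big((1+u)^{j+1}\pm(1-u)^{j+1}\big)T^j,
\]
except that the two edges of a bead of the core get $h_+^2-1$ together. A core
of size $n$ has at least $n$ unoccupied edges. Its contribution is thus a power
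of $\kappa$, times $T^n$, times at least $n/2$ factors taken from
$\{h_+,h_-,h_+^2-1\}$.

Let $|T_1|=T_c$ and $T_1\ne T_c$. Each of these three series $h$ converges for
$|T|\le1/2$, and satisfies $|h(T_1)|<h(T_c)$. Hence there exist $\eta<1$ and
$T_2\in(0,T_c)$ such that $|h(T)|\le\eta^2h(T_2)$ and $|T|\le T_2/\eta$ for $T$
near $T_1$. The sum over cores is then dominated by its value at $T_2$, and is
analytic near $T_1$. Finally, \eqref{eq:main} is obtained from $\sum Z_nT^n$ by
differentiation and integration.
\end{proof}

\subsection{The Ashkin--Teller model: proof of Theorem~\ref{thm:asympt}}

At $T=0$ we have $s=2p/\sin\phi$, which exceeds $\cot(\phi/2)$ because $u<1$.
By Lemma~\ref{lem:order}, the solution $(S,q)$ of~\eqref{eq:system} lies in
$\cD$ for small $T>0$. Let $(0,T^*)$ be the largest interval on which it
extends analytically while staying in $\cD$.

The series~\eqref{eq:main} has positive coefficients. By Pringsheim's theorem,
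$T^*\le T_c$, and $q$ increases on $(0,T^*)$ to a limit $q^*\le1$.
\begin{itemize}
\item If $q^*<1$, then $S$ is bounded. Its limit points are roots of the cubic
polynomial $U_S(\cdot,q^*)-\lambda$, and so it converges. By
Proposition~\ref{pro:fold} and the maximality of $T^*$, the limit of $(S,q)$
lies on $\Gamma_1$ or $\Gamma_2$. Then $\lambda\ne\lambda_c$ by
Lemma~\ref{lem:tip}.
\item If $q^*=1$, then $\rho\to1/\phi$ by Lemma~\ref{lem:tip}, and
$\lambda=\lambda_c$ by~\eqref{eq:sysV} and~\eqref{eq:V0}.
\end{itemize}

\smallskip\noindent{\bf First case: $\lambda\ne\lambda_c$.}
By Proposition~\ref{pro:fold}, $T$ is an analytic function of $q$ with a
non-degenerate critical point at $q^*$. Thus $\log q$ has a square root
singularity at $T^*$, and $T^*=T_c$. By Lemma~\ref{lem:aperiodic} and the
transfer theorem~\cite[Sec.~VI.3]{FS}, the coefficients of~\eqref{eq:main} are
equivalent to $CT_c^{-n}n^{-3/2}$, with $C>0$. Moreover, $q^*$ is a simple root
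of $\lambda_j(q)=\lambda$, so that $q^*$ and $T_c$ are analytic in
$(u,\kappa)$. This proves (i).

\smallskip\noindent{\bf Second case: $\lambda=\lambda_c$.}
Let $\xi=2\pi\psi/\tau$, so that $\beta=e^{-\xi}$ and
$\alpha=e^{-\phi\xi/\psi}$. Equations~\eqref{eq:ThetaL} and~\eqref{eq:L}, with
$d=0$, give
\[
T^*=\frac{\pi^2}3\Big(\frac{c\sin\phi}\phi\Big)^3,\qquad
1-\frac T{T^*}=\xi e^{-\xi}h(\xi),
\]
where $h$ is analytic in a right half-plane, and tends uniformly to
$12\pi/\phi$ as $\Re\xi\to\infty$. With $N=-\log(1-T/T^*)$, this reads
\[
\xi=N+\log\xi+\log h(\xi).
\]
Take $T$ in a small disc centred at $T^*$, slit along $[T^*,\infty)$. Then the
right-hand side is a contraction of the disc $|\xi-N|\le\frac12\Re N$. Hence
$\xi$ extends analytically to the slit disc, with $\xi\sim N$ and
$d\xi/dN\to1$ as $T\to T^*$. Since $\log q=-2\pi\psi/\xi$,
\[
T\frac d{dT}\log\frac qT\sim\frac{2\pi\psi}{(1-T/T^*)\log^2(1-T/T^*)}.
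\]
Thus $T^*=T_c$. By Lemma~\ref{lem:aperiodic} and the transfer theorem,
\[
\frac{(n+1)(n+2)}6\,Z_n\sim\frac{2\pi\psi}{\log^2n}\,T_c^{-n},
\]
which proves (ii).

\smallskip\noindent{\bf Near the critical curve.}
Let $(u,\kappa)$ tend to a point of this curve, with $d\ne0$. The functions
$\lambda_j$ are monotone in $q$ and continuous in $\phi$, so that $q^*\to1$. We
evaluate~\eqref{eq:ThetaL} at $q^*$. By~\eqref{eq:lambdaj}, we have
$\alpha d^2\sim4\pi^4\psi^4\beta/\phi^8$, and therefore
\[
\frac{T_c}{(c\sin\phi)^3}
=B_0(d)+\frac{8\pi^4\psi(\psi-\phi)}{\phi^5}\,\frac\beta\tau\,(1+o(1)).
\]
Finally, $\beta=(\sqrt{\beta/\alpha})^{\nu}$ and
$2\pi(\pi-\phi)/\tau=-\log\sqrt{\beta/\alpha}$. Using~\eqref{eq:lambdaj} once
more, we obtain (iii).\qed

\subsection{Two Ising models: proof of Theorem~\ref{thm:double}}

Take $K=0$ in~\eqref{eq:ukappa}, and let $y=e^{2J}$. Then
\[
c=\frac{\cosh2J}{\sinh^22J},\qquad p=\frac{\sinh2J}2,\qquad
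\gamma=-\frac1y,\qquad \frac\lambda{\sin^2\phi}=\frac{(y-1)(y-3)}{16}.
\]
Hence Theorem~\ref{thm:asympt} applies for all $J>0$, and the condition
$\lambda=\lambda_c$ is~\eqref{eq:Jc}. The right-hand side of~\eqref{eq:Jc} lies
strictly between $8$ and $24$, so that a solution must satisfy $y>5$. In this
range, the derivative of the left-hand side with respect to $y$ exceeds $6$,
while that of the right-hand side is
\[
\frac{32\pi^2}{3\phi^3\,y\sqrt{y^2-1}}<2 .
\]
Thus~\eqref{eq:Jc} has a unique root $J_c$, and this root is simple.

By~\eqref{eq:AT}, we have $A_n=(4\cosh^32J)^nZ_n$, and so
$\mu=4\cosh^3(2J)/T_c$. The three assertions now follow from those of
Theorem~\ref{thm:asympt}. For the last one, we use that $\lambda-\lambda_c$ is
equivalent to a non-zero multiple of $J-J_c$, and that
$|J-J_c|^{\nu(J)-\nu(J_c)}$ tends to $1$.\qed

\end{document}
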